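# Finiteness of diffeomorphism groups in all dimensions at least five

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a compact smooth manifold of dimension at least 5, with finite fundamental group and arbitrary boundary. We prove that $B\mathrm{Diff}_\partial(M)$ is of finite type and has finitely generated homotopy groups. The main new case is that of odd dimensions, including the 5-disc. We also prove the relative Sullivan–Wilkerson theorem for every finite CW pair $(X,A)$ with $\pi_1X$ finite.

## 1. Introduction

Manifolds are smooth and compact. A space is *of finite type* if it is weakly equivalent to a CW complex with finitely many cells in each dimension. A group is *of type $F_\infty$* if its classifying space is of finite type.

The Sullivan–Wilkerson theorem [Su, Wi] led Sullivan to the result that mapping class groups of closed simply connected high-dimensional manifolds are of type $F_\infty$. The natural question is whether the whole moduli space $B\mathrm{Diff}_\partial(M)$ has the same finiteness. The best previous results known to me are these.

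- For finite $\pi_1M$, the higher homotopy groups are finitely generated in the concordance stable range, roughly in degrees below $\dim M/3$. This combines work of Waldhausen, Igusa, Dwyer and Betley; see the introduction of [BKK].
- Kupers [Ku1] proved finiteness in all degrees for discs and closed 2-connected manifolds of dimension $\ne4,5,7$.
- Bustamante, Krannich and Kupers [BKK] proved it for closed manifolds of *even* dimension $\ge6$ with finite fundamental group. They state that they expect it in odd dimensions $\ge7$.
- Espic and Saleh [ES] proved that $\pi_0\mathrm{hAut}_A(X)$ is finitely presented when $X$ and $A$ are simply connected finite complexes. Kupers [Ku2] upgraded this to arithmeticity up to finite kernel. He deduced that mapping class groups are of type $F_\infty$ when $M$ and its boundary components are simply connected, and asked whether finiteness of $\pi_1M$ suffices.

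**Theorem A.** *Let $M$ be a connected manifold of dimension $d\ge5$ with finite fundamental group and arbitrary boundary. Then $\pi_0\mathrm{Diff}_\partial(M)$ is of type $F_\infty$, and $\pi_k\mathrm{Diff}_\partial(M)$ is finitely generated for every $k\ge1$. Consequently $B\mathrm{Diff}_\partial(M)$ is of finite type.*

This proves the statement expected in [BKK], extends it to dimension 5, and answers Kupers' question for smooth manifolds. Neither hypothesis can be dropped. The conclusion fails for high-dimensional tori and, by work of Baraglia and Lin, for some simply connected 4-manifolds; see [BKK].

Write $C(M)=\mathrm{Diff}(M\times I\text{ rel }M\times0\cup\partial M\times I)$ for the concordance group. Theorem A rests on the even-dimensional theorem of [BKK] and two new results.

**Theorem B.** *If $M$ is connected, of odd dimension $\ge5$, and has finite fundamental group, then $\pi_kC(M)$ is a finitely generated abelian group for every $k\ge0$.*

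**Theorem C.** *Let $(X,A)$ be a finite CW pair with $X$ connected and $\pi_1X$ finite. Then $\pi_0\mathrm{hAut}_A(X)$ is commensurable up to finite kernel with an arithmetic group.*

**Corollary D.** *The homotopy groups of $\mathrm{Diff}_\partial(D^d)$ and of $\mathrm{Top}(d)=\mathrm{Homeo}(\mathbb R^d)$ are finitely generated for all $d\ge5$. Theorem A also holds for $\mathrm{Homeo}_\partial(M)$, with $M$ smooth.*

**The method.** The earlier proofs use homological stability for diffeomorphism groups together with a computation of the stable homology. In odd dimensions the most general such computation is due to Lobo Fernandes [LF], and it requires dimension $\ge7$. We use no odd-dimensional theorem of either kind.

For a suitable $(2n+1)$-manifold $N$, we form a space $|\mathcal X|$ of $(2n+2)$-dimensional cobordisms on $N$, in which attaching an $(n+1)$-handle is a path. The monoid $BC(N)$ acts on it. This space can be deformed into two quite different subspaces.

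1. Attaching handles leads to cobordisms with homology only in degree $n+1$. There, cobordism categories show that the orbit map has finitely generated image on spherical homology classes.
2. Removing handles leads to cobordisms with homology only in degree $n$. There, a rank filtration shows that the orbit space has finitely generated homology.

The Serre spectral sequence then gives Theorem B.

Several ideas come from elsewhere. Spaces of manifolds modulo surgeries appear in Madsen–Weiss [MW] and in Perlmutter's parametrised Morse theory. Studying concordances through handlebodies is Waldhausen's manifold approach to $A$-theory. The rank filtration is modelled on Quillen's proof of finite generation for the $K$-groups of number rings. Using embedding calculus to control a quotient by the unknown group is an idea of Weiss, developed in [Ku1].

## 2. Preliminaries

Call a space *tame* if its homotopy groups in positive degrees are polycyclic-by-finite at every base point. Call it *small* if it also has finitely many components. We use the following standard facts; for the first three see [DDK] and [BKK, §1].

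**(F1)** Tame spaces are closed under homotopy fibres, total spaces of fibrations, and section spaces over finite CW pairs. A connected finite complex with finite fundamental group is small.

**(F2)** Polycyclic-by-finite groups and arithmetic groups are of type $F_\infty$. This property passes to and from subgroups of finite index. If $H\trianglelefteq G$ is of type $F_\infty$, then $G$ is of type $F_\infty$ if and only if $G/H$ is.

**(F3)** A connected space with fundamental group of type $F_\infty$ and finitely generated higher homotopy groups is of finite type. So is the total space of a fibration whose base and fibres are of finite type.

**(F4)** Let $\pi$ be finite and $g\ge3$. Stably free $\mathbb Z\pi$-modules of rank $g$ are free, and $GL_g(\mathbb Z\pi)\to\mathrm{Wh}(\pi)$ is onto. The reduced norm from $K_1(\mathbb Z\pi)$ to the units of the centre of $\mathbb Q\pi$ has finite kernel [Ba, Ol]. Hence
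$$\Gamma_g=\ker\big(GL_g(\mathbb Z\pi)\to\mathrm{Wh}(\pi)\big)$$
is arithmetic.

**(F5)** Suppose a finite free chain complex has no homology below degree $j$, and no cohomology above degree $j$ with any coefficients. Then it is equivalent to a stably free module placed in degree $j$ [Wa1, Lemma 2.3].

**Lemma 2.1** (cf. [Ku1, BKK]). *Let $M$ be a connected $m$-manifold with finite fundamental group. Let the $m$-manifold $W$ be built on a possibly empty part $\partial_0W$ of its boundary from handles of index $\le m-3$. Then the space of embeddings $W\to M$ extending a given embedding $\partial_0W\to\partial M$ is tame.*

*Proof.* The maps to the stages of the embedding calculus tower have connectivity tending to infinity [GW, GK]. The first stage and the layers are section spaces over finite CW pairs. Their fibres are the frame bundle of $M$ and total homotopy fibres of cubes of configuration spaces of $M$. These configuration spaces are homotopy equivalent to finite complexes with finite fundamental group. Apply (F1). ∎

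**Lemma 2.2.** *Let $M$ be connected with finite fundamental group, and let $M'$ be obtained from it by attaching handles of index $\ge3$. The homotopy fibre of $B\mathrm{Diff}_\partial(M)\to B\mathrm{Diff}_\partial(M')$ is tame. The homotopy fibre of $BC(M)\to BC(M')$ is connected and tame.*

*Proof.* It suffices to treat one handle $h$, which we view as a thickening of its cocore. The cocore has codimension $\ge3$. By isotopy extension, the first fibre is a union of components of $\mathrm{Emb}_\partial(h,M')$, and the second is a union of components of the space of concordance embeddings of $h$ in $M'$.

The latter space is connected, because concordance implies isotopy in codimension $\ge3$ [Hu]. It fibres over $\mathrm{Emb}_\partial(h,M')$ with fibre $\mathrm{Emb}_\partial(h\times I,M'\times I)$. Apply Lemma 2.1. ∎

**Lemma 2.3** (the half Whitney trick; cf. [Wa1, Ch. 4]). *Let $W$ be connected of dimension $2n+2\ge6$. Let $P\subset\partial W$ be connected and of codimension zero, with $\pi_1P\to\pi_1W$ onto. Let $D_1,\dots,D_r$ be embedded $(n+1)$-discs in $(W,P)$ in general position. Then every element of $\pi_{n+1}(W,P)$ is represented by an embedded disc disjoint from all the $D_i$.*

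*Proof.* Choose a generically immersed representative $\Delta$. Let $x$ be a double point of $\Delta$, or a point of some $\Delta\cap D_i$. In each of the two sheets, join $x$ to the boundary by an arc avoiding the other intersection points. Join the endpoints by an arc in $P$, chosen so that the resulting loop is null-homotopic in $W$.

Since $2+(n+1)<2n+2$, the loop bounds an embedded triangle whose interior misses all the discs. Pushing $\Delta$ across the triangle removes $x$. There is no framing obstruction, because nothing is prescribed along the third side. ∎

Now let $Z_0$ be a Hausdorff space, and let $Z_p\subset Z_0^{p+1}$ be open subsets closed under deleting entries. They form a semi-simplicial space $Z$. For a simplex $\sigma$, possibly empty, let $Z^\delta(\sigma)$ be the semi-simplicial *set* of those $\tau$ for which $(\sigma,\tau)$ is a simplex.

Call $Z$ *$b$-conic* if, for every collection of simplices involving at most $b$ vertices, there is a vertex $v$ such that $(\sigma,v)$ is a simplex for all $\sigma$ in the collection. The terminology is Barmak's.

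**Lemma 2.4.** *Let $c\ge1$.*

*(a) If $Z^\delta(\sigma)$ is $c$-connected whenever $-1\le\dim\sigma\le c$, then $|Z|$ is $c$-connected.*

*(b) There is a number $b$, depending only on $c$, such that $|Z|$ is $c$-connected whenever $Z$ is $b$-conic.*

*Proof.* (a) We use the discretisation argument of [GRW3]. Let $Z_{p,q}$ consist of the simplices $(\sigma,\tau)\in Z_{p+q+1}$, where $\sigma\in Z_p$ keeps its topology and $\tau$ is discrete. By openness, $|Z_{p,\bullet}|\to Z_p$ is a Serre microfibration with fibres $|Z^\delta(\sigma)|$. A microfibration with $c$-connected fibres is $(c+1)$-connected [GRW3, §2]. Hence $|Z_{\bullet,\bullet}|\to|Z|$ is $c$-connected. The straight-line homotopy from $\sigma$ to $\tau$ shows that this map factors, up to homotopy, through the $c$-connected space $|Z^\delta(\emptyset)|$.

(b) The sets $Z^\delta(\sigma)$ in (a) are $(b-c-1)$-conic, so it suffices to treat semi-simplicial sets. Take $b\ge5$. Any two vertices are joined by a path of length two, and loops of length at most five can be coned off. So the realisation is simply connected.

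Next construct a contraction $s$ of the augmented chain complex through degree $c$. Suppose inductively that $s$ sends each $(p-1)$-simplex to a chain involving at most $b_{p-1}$ vertices. For a $p$-simplex $\tau$, the cycle $\tau-s\partial\tau$ involves at most $(p+1)(1+b_{p-1})$ vertices. If $b$ is at least this large, define $s\tau$ to be a cone on that cycle, with the appropriate sign. The Hurewicz theorem finishes the proof. ∎

## 3. Cobordisms modulo middle-dimensional handles

In §§3–5 let $d=2n+1$ with $n\ge2$.

### Reduction and notation

Let $M$ be as in Theorem B, and put $\pi=\pi_1M$. Choose a handle decomposition of $M$ with one 0-handle, and let $N$ be the union of the handles of index $\le2$. By Lemma 2.2, it suffices to prove Theorem B for $N$.

We have $N\cong L\times I$ for a $2n$-manifold $L$ with handles of index $\le2$. Indeed, the 0- and 1-handles form a product $L_1\times I$. By general position, the attaching circles of the 2-handles can be isotoped into $\partial L_1\times\{1/2\}$. Their framings destabilise because $\pi_1SO(2n-2)\to\pi_1SO(2n-1)$ is onto.

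Put $B=L$. A *$\theta$-structure* on a manifold $W$ is a map $\ell\colon W\to B$ with a stable isomorphism $TW\cong\ell^*TL$. In dimension $j$ this is the tangential structure
$$\theta_j\colon B\times_{BO}BO(j)\to BO(j).$$
Its source is of finite type and maps to $B$ by a $j$-connected map. So $\Omega^\infty MT\theta_j$ has finitely generated homotopy groups, and each of its components has finitely generated homology groups.

Call a $\theta$-manifold *good* if $\ell$ is $n$-connected. The manifold $K=\partial N$ is good, since $(N,K)$ is $(d-3)$-connected and $d-3\ge n$. Write $K=(L\times1)\cup L'$, where $L'\cong L$ is the closure of the complement.

We need two known theorems.

**Input I** ([GMTW]; [GRW1, Corollary 2.17, Theorems 3.1 and 4.1]). *Let $\mathcal G$ be the following topological category. Its objects are the closed good $2n$-manifolds containing $L'$. Its morphisms are the $\theta$-cobordisms that are products over $L'$ and are $(n-1)$-connected relative to their outgoing boundary. Then $\Omega B\mathcal G\simeq\Omega^\infty MT\theta_d$.*

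This is the case $\kappa=l=n-1$ of the cited theorems. Their hypotheses are that $2\kappa\le d-2$, $2(l+1)<d$ and $l\le\min(\kappa,d-\kappa-2)$, that $L'$ has handles of index $\le n$, and that $L'\to B$ is $n$-connected. All of them hold here. The morphisms of $\mathcal G$ are good.

**Input II** ([GRW2, Theorems 1.2 and 1.5]). *For a closed nonempty $\theta$-manifold $S$ of dimension $d$, let $\mathcal N(S)$ be the moduli space of $\theta$-nullbordisms of $S$ with $(n+1)$-connected structure map. Let $\mathcal N_\infty(S)$ be its telescope under connected sum with $S^{n+1}\times S^{n+1}$, carrying the standard structure. If nonempty, $\mathcal N_\infty(S)$ admits a homology equivalence to $\Omega^\infty MT\theta_{d+1}$. Gluing on a $\theta$-cobordism from $S$ to $S'$ that is $n$-connected relative to $S$ induces a homology equivalence $\mathcal N_\infty(S)\to\mathcal N_\infty(S')$.*

A *moduli space* is the disjoint union, over diffeomorphism types, of the homotopy orbits of the diffeomorphism group on the space of the indicated data. As in [GRW1], we model it by collared submanifolds of $\mathbb R^\infty$. We let the interval in $N=L\times I$ have variable length, so that gluing is strictly associative. Corners created by a handle are rounded by a fixed rule in the coordinates of that handle. Thus operations on disjoint handles commute, as in [MW].

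### The cubical spaces

A *surgery datum* on a good $d$-manifold $P$ is an embedding $S^n\times D^{n+1}\to\operatorname{int}P$, together with an extension of the $\theta$-structure over the handle $D^{n+1}\times D^{n+1}$. It has a class in $\pi_{n+1}(B,P)$, defined up to the action of $\pi$. Since $2n<d$, surgery below the middle dimension [Wa1, Ch. 1] gives:

**(GP)** Every class in $\pi_{n+1}(B,P)$ comes from a surgery datum. Its core sphere can be chosen to miss any finite collection of embedded $n$-spheres.

For a closed good $2n$-manifold $Q$, let $\mathcal Y(Q)_q$ be the moduli space of good $d$-manifolds $P$ with boundary $Q$, equipped with an ordered list of $q$ disjoint surgery data. Let the face $d_i^0$ forget the $i$th datum, and let $d_i^1$ perform that surgery. This is a semi-cubical space, with realisation
$$|\mathcal Y(Q)|=\Big(\coprod_q\mathcal Y(Q)_q\times[0,1]^q\Big)\Big/\sim.$$
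Put $\mathcal Y=\mathcal Y(K)$.

Let $\mathcal X_0$ be the moduli space of $\theta$-cobordisms $V$ from $N$ to some $P$, trivialised over $K$, such that
$$P\to V\quad\text{and}\quad V\to B\quad\text{are $n$-connected}.$$
Diffeomorphisms fix $N$ and the side boundary, but *may move $P$*. Let $\mathcal X_q$ be the moduli space of such $V$ with $q$ ordered disjoint surgery data on $P$. Now $d_i^0$ forgets a datum and $d_i^1$ attaches its handle. Taking the outgoing boundary gives a map $\mathcal X\to\mathcal Y$.

Homology of pairs of manifolds has coefficients in $\mathbb Z\pi$. Since $N\to B$ is an equivalence, the Hurewicz theorem gives finitely generated modules
$$E(V)=H_n(V,N)\cong\pi_{n+1}(B,V),\qquad J(V)=H_{n+1}(V,P)\cong\pi_{n+1}(V,P).$$
The map $\pi_{n+1}(B,P)\to E(V)$ is onto, because $\pi_n(V,P)=0$.

**Lemma 3.1.** *Let $V'$ be obtained from a $\theta$-cobordism $V$ on $N$ by attaching $q$ disjoint $(n+1)$-handles with $\theta$-structure. Let $P$ and $P'$ be the outgoing boundaries.*

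*(a) $P$ is good if and only if $P'$ is good. Also $V\in\mathcal X_0$ if and only if $V'\in\mathcal X_0$.*

*(b) In that case, $E(V')$ is the quotient of $E(V)$ by the attaching classes, and $J(V)$ is the quotient of $J(V')$ by the classes of the cocores.*

*(c) If $V\in\mathcal X_0$ and $J(V)=0$, then $E(V)$ is stably free and is the only homology of $(V,N)$. Moreover $J(V')=0$ exactly when the attaching classes define a split injection $(\mathbb Z\pi)^q\to E(V)$. The rank of $E$ then drops by $q$.*

*Proof.* Write $V'=V\cup_PT$. The maps $P\to T\leftarrow P'$ and $V\to V'$ are $n$-connected, so they are isomorphisms on $\pi_1$. This gives the assertions about maps to $B$.

Excision gives $H_*(V,P)=H_*(V',T)$, and $(T,P')$ has cells only in dimension $n+1$, namely the cocores. The sequences of the triples $(V',T,P')$ and $(V',V,N)$ give the rest of (a) and (b).

If $J(V)=0$, then $(V,P)$ is $(n+1)$-connected. By duality, $(V,N)$ has no cohomology above degree $n$, so (F5) applies. The chain complex of $(V',N)$ is then equivalent to $(\mathbb Z\pi)^q\to E(V)$. Finally, $J(V')\cong H^{n+1}(V',N)$ is the cokernel of the dual map. ∎

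Part (a) shows that the face maps are defined. It also gives a second description of $\mathcal X_q$, from the top vertex. It is the moduli space of $V'\in\mathcal X_0$ with $q$ disjoint *handles*
$$(D^{n+1}\times D^{n+1},\,D^{n+1}\times S^n)\hookrightarrow(V',P').$$
In this description $d_i^0$ removes a handle and $d_i^1$ forgets it.

Define two semi-cubical subspaces of $\mathcal X$:

- $\mathcal X^+$ consists of the cubes whose vertices all have $E=0$.
- $\mathcal X^-$ consists of the cubes whose vertices all have $J=0$ and $\operatorname{rank}E\ge3$.

The space $\mathcal X_0^+$ is closed under attaching handles, and $\mathcal X_0^-$ is closed under removing them.

**Proposition 3.2.** *The inclusions $|\mathcal X^+|\subset|\mathcal X|\supset|\mathcal X^-|$ are weak equivalences.*

*Proof.* First consider $\mathcal X^+$. Given a cube with bottom vertex $V$, a *block* is a nonempty finite list of disjoint surgery data, disjoint from those of the cube, whose classes generate $E(V)$. Let $\mathcal R_{q,p}$ be the moduli space of $q$-cubes with $p+1$ ordered disjoint blocks. It is semi-simplicial in $p$, and semi-cubical in $q$ by Lemma 3.1(b).

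The homotopy fibre of $|\mathcal R_{q,\bullet}|\to\mathcal X_q$ is the realisation of the space of lists of disjoint blocks on a fixed cube. Shrinking tubular neighbourhoods shows that we may require only the cores of different blocks to be disjoint. By (GP), the resulting space is $b$-conic for every $b$, so it is weakly contractible by Lemma 2.4.

Let $\mathcal R^+$ be the part of $\mathcal R$ over $\mathcal X^+$. We have shown that
$$(|\mathcal R|,|\mathcal R^+|)\longrightarrow(|\mathcal X|,|\mathcal X^+|)\tag{1}$$
is a weak equivalence of pairs.

A point of $|\mathcal R|$ consists of a cube, blocks $\beta_0,\dots,\beta_p$, and coordinates $u\in[0,1]^q$ and $t\in\Delta^p$. Append the blocks, in order, to the data of the cube. At time $s\in[0,1]$, keep the coordinates $u$ and give every datum in $\beta_i$ the coordinate
$$s\,t_i/\max_jt_j.$$
This respects all face identifications, so it defines a homotopy of maps of pairs starting at (1). At $s=1$ some block has all its coordinates equal to 1, so the point lies in $|\mathcal X^+|$. Thus (1) compresses into $|\mathcal X^+|$, which proves the first assertion.

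For $\mathcal X^-$, use the description from the top vertex $V'$ and exchange the roles of 0 and 1. A block is now a nonempty list of disjoint handles in $V'$, disjoint from those of the cube, whose removal gives an element of $\mathcal X_0^-$. Let $Z$ be the space of lists of blocks with disjoint cocores. We only need to show again that $|Z|$ is weakly contractible. By Lemma 2.4(a), it suffices to contract every finite subcomplex of every $Z^\delta(\sigma)$ inside $Z^\delta(\sigma)$.

Replace each vertex $x$ of the subcomplex by a nearby parallel copy $x'$, chosen so that all the new cocores are in general position. If the copies are close enough, the simplices $(x_0,\dots,x_i,x_i',\dots,x_p')$ give a homotopy from the inclusion to the map $x\mapsto x'$.

By Lemma 2.3, we can represent generators of $J(V')$, and three further classes, by disjoint embedded discs that miss the cocores of the cube, of $\sigma$, and of all the $x'$. Push these discs off the handles of the cube and thicken them. By Lemma 3.1 they form a block. This block is a cone vertex for the perturbed subcomplex. ∎

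### The action

Let $\mathcal A\subset\mathcal X_0$ be the moduli space of cobordisms diffeomorphic to the product $V_0=N\times I$. A product has a contractible space of $\theta$-structures extending the given one, so
$$\mathcal A\simeq BC(N).$$
Concatenation in the interval direction of $N=L\times I$ makes $\mathcal A$ a connected topological monoid. It acts in the same way on $\mathcal X$, preserving $E$, $J$ and $\mathcal X^\pm$. Let
$$\omega\colon\mathcal A\to|\mathcal X^+|\subset|\mathcal X|$$
be the orbit map of $V_0$.

## 4. The image of the orbit map

**Lemma 4.1.** *Let $W$ be a good cobordism between closed good $2n$-manifolds $Q$ and $Q'$. Gluing on $W$ induces a weak equivalence $|\mathcal Y(Q)|\to|\mathcal Y(Q')|$.*

*Proof.* The pair $(W,Q)$ is $(n-1)$-connected, so gluing preserves goodness. Since $\theta$ is a stable structure, the reversed cobordism $\overline W$ has a good $\theta$-structure for which $P_0=W\cup\overline W$ is $\theta$-bordant, relative to the boundary, to $P_1=Q\times I$.

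We argue as in Kreck's modified surgery. By surgery below the middle dimension, choose such a bordism $U$ with $(n+1)$-connected structure map. Then both pairs $(U,P_i)$ are $n$-connected. By duality and (F5), the homology of $(U,P_0)$ is a stably free module in degree $n+1$. After connected sums with $S^{n+1}\times S^{n+1}$, it has a basis for which the Whitehead torsion vanishes, by (F4).

Represent this basis by disjoint embedded discs, using Lemma 2.3. The complement of the resulting handles is an $s$-cobordism of dimension $\ge6$, hence a product. So $P_1$ is obtained from $P_0$ by a list of disjoint surgeries.

Append this list to every cube, and let its coordinates run together from 0 to 1. This is a homotopy from gluing on $P_0$ to gluing on a collar. Thus gluing on $W$ has a left homotopy inverse, namely gluing on $\overline W$. The same argument applies to $\overline W$, so both maps are weak equivalences. ∎

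**Proposition 4.2.** *For every $k\ge1$, the image of $\pi_k\mathcal A\to H_k(|\mathcal X|;\mathbb Z)$ under $\omega$ and the Hurewicz map is finitely generated.*

*Proof.* By Lemma 4.1, the category $\mathcal G$ acts on the spaces $|\mathcal Y(Q)|$ by weak equivalences. They therefore form a fibration over $B\mathcal G$, and the map
$$\mathcal G(K,K)\to|\mathcal Y|,\qquad W\mapsto N\cup W,$$
factors up to homotopy through $\Omega B\mathcal G$.

The outgoing boundary of an element of $\mathcal A$ is a cobordism from $L$ to $L$. Adding the product over $L'$ makes it an element of $\mathcal G(K,K)$. Up to a collar, the composite $\mathcal A\to|\mathcal X^+|\to|\mathcal Y|$ factors through this construction. By Input I, the subgroup
$$A_0=\ker(\pi_k\mathcal A\to\pi_k|\mathcal Y|)$$
has finitely generated quotient. It remains to control the image of $A_0$.

Let $t\colon\mathcal X^+\to\mathcal X^+$ be concatenation with $V_0\#(S^{n+1}\times S^{n+1})$. This cobordism is the top vertex of a 2-cube with bottom vertex in $\mathcal A$. Appending that 2-cube shows that $|t|$ is homotopic to the action of an element of $\mathcal A$, and hence to the identity. So the inclusion of $|\mathcal X^+|$ in the telescope $|\mathcal X^+[t^{-1}]|$ is a weak equivalence. The map $t$ covers the addition of a collar on $\mathcal Y$, which is a levelwise equivalence.

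The condition $E(V)=0$ says that $V\to B$ is $(n+1)$-connected. For such $V$ and good $P$, the map $P\to V$ is automatically $n$-connected. So the homotopy fibre of
$$\mathcal X_q^+[t^{-1}]\to\mathcal Y_q[t^{-1}]\simeq\mathcal Y_q$$
over a cube with bottom vertex $P$ is $\mathcal N_\infty(N\cup_KP)$.

On these fibres, $d_i^0$ is the identity and $d_i^1$ attaches an $(n+1)$-handle. By Input II, both are homology equivalences. The homology fibration theorem [MS] now shows that the homotopy fibre $\Phi$ of $|\mathcal X^+|\to|\mathcal Y|$ over $N$ is homology equivalent to $\mathcal N_\infty(N\cup_KN)$. By Input II again, each component of $\Phi$ has finitely generated homology groups.

The elements of $\omega_*A_0$ lift to $\pi_k\Phi$. Their Hurewicz images therefore lie in the image of the $k$th homology of the base component of $\Phi$, which is finitely generated. ∎

## 5. The rank filtration and the proof of Theorem B

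For $g\ge3$, let $\mathcal V_g\subset\mathcal X_0^-$ be the part where $E$ has rank $g$. Let $F_g\subset\mathcal X^-$ consist of the cubes whose bottom vertex has rank at most $g$. It is $\mathcal A$-invariant, and its cubes have dimension at most $g-3$.

**Proposition 5.1.** *The connectivity of $|F_g|\to|\mathcal X^-|$ tends to infinity with $g$.*

*Proof.* Let $\mathcal S_p$ be the space of $(p+1)$-cubes in $\mathcal X^-$ whose bottom vertex has rank exactly $g$. With the faces $d_i^0$, this is a semi-simplicial space over $\mathcal V_g$.

A cube is the cone, from its bottom vertex, on the union of the faces where some coordinate equals 1. The map $t\mapsto t/\max_jt_j$ identifies this union with a simplex. Hence $|F_g|$ is the homotopy pushout of
$$\mathcal V_g\longleftarrow|\mathcal S|\longrightarrow|F_{g-1}|.$$
It suffices to show that the connectivity of the homotopy fibres of $|\mathcal S|\to\mathcal V_g$ tends to infinity.

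Fix $V\in\mathcal V_g$. By Lemma 3.1(c), and after shrinking tubular neighbourhoods, the fibre is the realisation of the following space $Z$. A simplex is a list of at most $g-3$ surgery data with disjoint cores, whose classes define a split injection into $E(V)$.

By (F4), we have $E(V)\cong\mathbb Z\pi\otimes\mathbb Z^g$. Any $b$ elements of this module have at most $b|\pi|$ coefficient vectors in $\mathbb Z^g$. If $g>b|\pi|+3$, some surjection $f\colon\mathbb Z^g\to\mathbb Z$ kills all these vectors. Choose $v\in E(V)$ with $(1\otimes f)(v)=1$. Appending $v$ to any split injective list of the given elements gives another split injective list.

By (GP), the class $v$ comes from a surgery datum whose core misses the given cores. Thus $Z$ is $b$-conic, and Lemma 2.4(b) applies. ∎

**Proposition 5.2.** *The space $|F_g|$ is connected, and the homotopy orbit space $|F_g|/\!\!/\mathcal A$ has finitely generated integral homology groups.*

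*Proof.* Let $\widetilde{\mathcal V}_g$ be the space of $V\in\mathcal V_g$ with a basis of $E(V)$ for which the Whitehead torsion of $(V,N)$ vanishes. By (F4), this is an $\mathcal A$-equivariant principal $\Gamma_g$-cover of $\mathcal V_g$.

Consider the standard element
$$V_g=V_0\,\natural^g(S^n\times D^{n+2}),$$
with the standard basis and the standard stable framing on the summands. Its outgoing boundary is $P_g=N\#^g(S^n\times S^{n+1})$. Gluing cobordisms diffeomorphic to products onto $P_g$ gives a map
$$BC(P_g)\to\widetilde{\mathcal V}_g.\tag{2}$$

*Step 1: the homotopy fibres of (2) are nonempty, connected and tame.*

View $V_g$ as a collar on $N$ with $g$ handles of index $n$. For $V\in\widetilde{\mathcal V}_g$, let $\mathrm{Emb}^\theta(V_g,V)$ be the space of embeddings relative to $N$, together with a homotopy from the induced $\theta$-structure to the standard one. The space of $\theta$-structures on the handles is $(\Omega^n\mathrm{hofib}(B\to BO))^g$, which is tame. So $\mathrm{Emb}^\theta(V_g,V)$ is tame by Lemma 2.1.

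A generic one-parameter family of $n$-discs in a $(2n+2)$-manifold has no double points. By this and immersion theory, the map from embeddings of the handles to stable bundle maps is 1-connected. Imposing $\theta$-structures on both sides gives a 1-connected map
$$\mathrm{Emb}^\theta(V_g,V)\to\{\text{maps }V_g\to V\text{ under }N\text{ and over }B\}\simeq\big(\Omega^n\mathrm{hofib}(V\to B)\big)^g.$$
Thus $\pi_0\mathrm{Emb}^\theta(V_g,V)=E(V)^g$. Exactly one component carries the standard basis to the given one.

An embedding in that component is a simple homotopy equivalence, and its complement has fundamental group $\pi$. The complement is therefore an $s$-cobordism on $P_g$, hence a product. By isotopy extension, this component is the homotopy fibre of (2).

In particular $\mathcal V_g$ is connected. Cancelling a handle joins $V_g$ to $V_{g-1}$ by an edge, so $|F_g|$ is connected.

*Step 2: $\mathcal V_g/\!\!/\mathcal A$ is of finite type.*

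Let $N_g=N\,\natural^g(S^n\times D^{n+1})$. Attaching handles of index $n+1\ge3$ to $N_g$ in one way gives $P_g$. Attaching them in another way cancels the $n$-handles and gives back $N$. So the orbit map of $V_g$ factors as
$$\mathcal A\xrightarrow{\ i\ }BC(N_g)\xrightarrow{\ j\ }\widetilde{\mathcal V}_g.$$
By Lemma 2.2 and Step 1, the map $j$ has connected tame fibre, and $i$ has a retraction with connected tame fibre $\Psi$.

It follows that $\pi_kBC(N_g)=\pi_k\Psi\rtimes\pi_k\mathcal A$. Hence $(ji)_*$ has polycyclic-by-finite kernel and cokernel in every degree. For $k=1$ we use that $j_*$ is onto and that the image of $(ji)_*$ is normal, since
$$\mathcal A\to\widetilde{\mathcal V}_g\to\widetilde{\mathcal V}_g/\!\!/\mathcal A$$
is a fibre sequence. The same sequence now shows that $\widetilde{\mathcal V}_g/\!\!/\mathcal A$ is small. This space is the fibre of $\mathcal V_g/\!\!/\mathcal A\to B\Gamma_g$. Apply (F2)–(F4).

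*Step 3: cubes.*

The cubes of $\mathcal X_q^-$ whose top vertex has rank $h$ fibre $\mathcal A$-equivariantly over $\mathcal V_h$. The fibre is the space $\mathcal D$ of $q$ disjoint handles in $(V_h,P_h)$. We claim that $\mathcal D$ is small.

Restriction to the boundary maps $\mathcal D$ to a space of embeddings of thickened $n$-spheres in $P_h$. Its fibres are spaces of embeddings of thickened $(n+1)$-discs in $V_h$ with fixed boundary. Both codimensions equal $n+1\ge3$, so $\mathcal D$ is tame by Lemma 2.1.

By general position, the $q$ discs can be moved off the cores of the $n$-handles of $V_h$. They can therefore be moved into a collar $P_h\times[0,1]$ of the outgoing boundary $P_h\times1$. Push a finger from the centre of each disc, so that the disc meets $P_h\times[0,\frac13]$ in a small standard disc. What remains is a concordance of $q$ embedded $n$-spheres in $P_h$, of codimension $\ge3$. By [Hu], it is isotopic to the product concordance relative to its lower end. So the discs are isotopic to standard ones. Only finitely many choices of orientation remain, which proves the claim.

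By Step 2 and (F3), each $(F_g)_q/\!\!/\mathcal A$ is of finite type. Realisation commutes with homotopy orbits, so the proposition follows. ∎

**Proof of Theorem B.** We show by induction on $k\ge1$ that the abelian group $\pi_k\mathcal A=\pi_{k-1}C(N)$ is finitely generated.

Assume this in degrees below $k$. Since $\mathcal A$ is a connected $H$-space, Serre's theory shows that $H_i\mathcal A$ is finitely generated for $i<k$, and that $\pi_k\mathcal A\to H_k\mathcal A$ has finitely generated kernel.

By Propositions 3.2 and 5.1, we can choose $g$ with $H_k|F_g|\cong H_k|\mathcal X|$. Consider the Serre spectral sequence of
$$\mathcal A\to|F_g|\to|F_g|/\!\!/\mathcal A.$$
The coefficients are constant, because this fibration is pulled back from the simply connected space $B\mathcal A$. By Proposition 5.2, the groups $E^2_{p,q}$ with $q<k$ are finitely generated. Every differential into position $(0,k)$ starts in such a position. Hence $H_k\mathcal A\to H_k|F_g|$ has finitely generated kernel.

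The fibre inclusion is the orbit map of $V_3$. In $|\mathcal X|$ it is homotopic to $\omega$, since edges join $V_3$ to $V_0$. So the homomorphism $\pi_k\mathcal A\to H_k|\mathcal X|$ has finitely generated kernel. Its image is finitely generated by Proposition 4.2. ∎

## 6. The relative Sullivan–Wilkerson theorem

Adding a base point changes $\pi_0\mathrm{hAut}(X)$ only by a finite kernel, so assume $A\ne\emptyset$. Put $\pi=\pi_1X$, and let $\widetilde A$ be the preimage of $A$ in the universal cover $\widetilde X$.

Let $\mathcal E$ be the group of homotopy classes of $\pi$-equivariant self-equivalences of $\widetilde X$ relative to $\widetilde A$. This is the subgroup of $\pi_0\mathrm{hAut}_A(X)$ acting trivially on homotopy classes of paths with endpoints in $A$, so it has finite index. Theorem C follows from a more precise statement.

**Theorem 6.1.** *There are a linear algebraic group $\mathbf G$ over $\mathbb Q$ and a homomorphism $\mathcal E\to\mathbf G(\mathbb Q)$ with finite kernel and arithmetic image. The action of $\mathcal E$ on $H^*(\widetilde X;\mathbb Q)$ extends to an algebraic representation of $\mathbf G$ commuting with $\pi$. Its action on $H^*(X\cup_AX;\mathbb Q)$ by $f\cup\mathrm{id}$ also extends to an algebraic representation.*

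*Proof.* We define the groups by their functors of points, on commutative $\mathbb Q$-algebras $\Lambda$. We use one observation repeatedly. Suppose that $1\to\mathbf U\to\mathbf G\to\mathbf S\to1$ is a sequence of group functors, exact at every $\Lambda$, and that $\mathbf U$ and $\mathbf S$ are linear algebraic groups. Lifting the universal point of $\mathbf S$ gives $\mathbf G\cong\mathbf U\times\mathbf S$ as functors to sets. So $\mathbf G$ is a linear algebraic group.

Let $X_s$ be the $s$th Postnikov stage of $\widetilde X$, regarded as a space with $\pi$-action under $\widetilde A$. Thus $X_1\simeq *$. Write $\Omega^*$ for Sullivan's polynomial forms. Let $\mathrm{Map}_\Lambda(X_r,X_s)$ be the derived space of $\pi$-equivariant maps of commutative differential graded $\Lambda$-algebras
$$\Omega^*(X_s)\otimes\Lambda\to\Omega^*(X_r)\otimes\Lambda$$
over $\Omega^*(\widetilde A)\otimes\Lambda$. We also allow the symbol $\Lambda=\mathbb Z$, for which we mean the derived space of equivariant maps $X_r\to X_s$ under $\widetilde A$.

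Let $\mathbf G_s(\Lambda)$ be the group of units of $\pi_0\mathrm{Map}_\Lambda(X_s,X_s)$. For $\Lambda=\mathbb Z$, call this group $\mathcal E_s$. We prove the following by induction on $s$, the case $s=1$ being trivial.

(i) For $j\ge1$, the group $\pi_j(\mathrm{Map}_{\mathbb Z}(X_s,X_s),\mathrm{id})$ is finitely generated. Its tensor product with $\Lambda$ is naturally $\pi_j(\mathrm{Map}_\Lambda(X_s,X_s),\mathrm{id})$.

(ii) $\mathbf G_s$ is a linear algebraic group, and $\mathcal E_s\to\mathbf G_s(\mathbb Q)$ has finite kernel and arithmetic image.

Put $\Pi=\pi_s\widetilde X$ and $h^i(X_r)=H^i((X_r)_{h\pi},A;\Pi)$. These groups are finitely generated. The space $X_s$ is the fibre of an equivariant map $X_{s-1}\to K(\Pi,s+1)$. The lift of $\widetilde A$ makes this map a class $\kappa\in h^{s+1}(X_{s-1})$.

By the Hirsch lemma, $\Omega^*$ turns this fibre sequence into a homotopy pushout. The forms on $K(\Pi,s+1)$ are equivalent to the free algebra on $\mathrm{Hom}(\Pi,\mathbb Q)$ in degree $s+1$. So for every $\Lambda$, including $\mathbb Z$, there is a natural fibre sequence
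$$\mathrm{Map}_\Lambda(X_r,X_s)\to\mathrm{Map}_\Lambda(X_r,X_{s-1})\to\mathcal H,\qquad\pi_j\mathcal H=h^{s+1-j}(X_r)\otimes\Lambda.\tag{3}$$

The pair $(X_{s-1},X_s)$ is $s$-connected. Applying (3) to the lower stages therefore gives
$$\mathrm{Map}_\Lambda(X_s,X_{s-1})\simeq\mathrm{Map}_\Lambda(X_{s-1},X_{s-1}).\tag{4}$$

Take $r=s$ in (3). In characteristic zero, homomorphisms of vector groups are linear, and commutative extensions of vector groups are vector groups. The long exact sequence, (4) and the five lemma then give (i).

By (4), an automorphism of $X_s$ induces automorphisms of $X_{s-1}$ and of $H_{s+1}(X_{s-1},X_s)=\Pi$. In the algebraic setting we use the dual cohomology module. This gives a homomorphism
$$\mathbf G_s(\Lambda)\to\mathbf G_{s-1}(\Lambda)\times\mathrm{Aut}_{\Lambda\pi}(\Pi\otimes\Lambda).\tag{5}$$

The image of (5) is the stabiliser of $\kappa\otimes1$. It lies in the stabiliser because $\kappa$ is the image of the fundamental class of $(X_{s-1},X_s)$. Conversely, a pair fixing $\kappa\otimes1$ induces an automorphism of the homotopy fibre, or of the corresponding pushout.

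To find the kernel, note that by (3) the classes of lifts of the identity of $X_{s-1}$ form a torsor under $h^s(X_s)\otimes\Lambda$. There is an exact sequence
$$0\to h^s(X_{s-1})\to h^s(X_s)\to\mathrm{End}_\pi(\Pi),$$
whose last map records the change in the induced endomorphism of $\Pi$. So the lifts that act trivially on $\Pi$ are the translations by $h^s(X_{s-1})\otimes\Lambda$. The kernel of (5) is the quotient of this group by the image of $\pi_1\mathrm{Map}_\Lambda(X_{s-1},X_{s-1})$. By (i), it equals $U\otimes\Lambda$ for a finitely generated abelian group $U$.

We obtain compatible exact sequences
$$1\to U\to\mathcal E_s\to S\to1,\qquad1\to U\otimes\Lambda\to\mathbf G_s(\Lambda)\to\mathbf S(\Lambda)\to1.$$
The action on $h^{s+1}(X_{s-1})\otimes\Lambda$ is natural in $\Lambda$, hence algebraic. So $\mathbf S$ is a linear algebraic group, and therefore $\mathbf G_s$ is one too.

The torsion of $h^{s+1}(X_{s-1})$ is finite, so $S$ has finite index in the stabiliser of the rationalisation of $\kappa$. By induction, $S\to\mathbf S(\mathbb Q)$ has finite kernel and arithmetic image. Hence $\mathcal E_s\to\mathbf G_s(\mathbb Q)$ has finite kernel, and its image $\Gamma$ meets $U\otimes\mathbb Q$ in a lattice.

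It remains to compare $\Gamma$ with an arithmetic subgroup $\Gamma'\subset\mathbf G_s(\mathbb Q)$; compare [Ku2, §2]. After passing to finite index, both have the same finitely generated image $S_0$ in $\mathbf S(\mathbb Q)$. Lift its generators to $\gamma_i\in\Gamma$ and $\gamma_i'\in\Gamma'$. For a suitable integer $e$, the $S_0$-invariant lattice
$$U'=e^{-1}\big(\Gamma\cap(U\otimes\mathbb Q)\big)$$
contains $\Gamma'\cap(U\otimes\mathbb Q)$ and all the $\gamma_i^{-1}\gamma_i'$. Then $\Gamma U'=\Gamma'U'$ contains both groups with finite index. This proves (ii).

For $s>\dim X+1$ we have $\mathcal E=\mathcal E_s$, and we put $\mathbf G=\mathbf G_s$. In degrees at most $\dim X$, the two representations can be computed from $\Omega^*(X_s)$ and from its homotopy fibre product with itself over $\Omega^*(\widetilde A)$, taking $\pi$-invariants in the second case. The resulting actions are natural in $\Lambda$, hence algebraic. ∎

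## 7. Mapping class groups and the proof of Theorem A

**Proposition 7.1.** *For $M$ as in Theorem A, the group $\pi_0\mathrm{Diff}_\partial(M)$ is of type $F_\infty$.*

*Proof.* We follow the surgery argument of [Su, BKK], using Theorem 6.1 and the double $DM$ to handle the boundary. We may assume $\partial M\ne\emptyset$. Indeed, removing a disc changes the group only by finite kernel and finite index, because the frame bundle of $M$ has finite $\pi_0$ and $\pi_1$.

Consider
$$\rho\colon\pi_0\mathrm{Diff}_\partial(M)\to\pi_0\mathrm{hAut}_\partial(M).$$
We use Wall's theorems for finite $\pi$ [Wa1, Ch. 13A; Wa2]. The groups $L_j^s(\mathbb Z\pi,w)$ are finitely generated. They are finite for odd $j$, and for even $j$ the multisignature has finite kernel.

*The kernel of $\rho$ is polycyclic.* It is an extension of a quotient of the structure group $\mathcal S_\partial(M\times I)$ by a quotient of $\pi_0C(M)$. The first is polycyclic by the surgery exact sequence. The second is polycyclic for odd $d$ by Theorem B. For even $d\ge6$, use the exact sequence
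$$\mathrm{Wh}_1^+(\pi;\mathbb Z/2\oplus\pi_2M)\to\pi_0C(M)\to\mathrm{Wh}_2(\pi)$$
of [HW, Ig]. Its outer terms are finitely generated abelian groups when $\pi$ is finite.

*An arithmetic group containing most of the image.* Take $\mathcal E$ as in §6 for the pair $(M,\partial M)$. Let $\mathcal E_1\subset\mathcal E$ consist of the simple equivalences $f$ for which $f\cup\mathrm{id}$ fixes the rational Pontryagin classes of $DM$.

The second condition is algebraic by Theorem 6.1. For the first, the image of the torsion of $f$ in $K_1(\mathbb Q\pi)$ is the alternating product of its actions on the groups $H_i(\widetilde M;\mathbb Q)$. The reduced norm of this product is an algebraic homomorphism on $\mathbf G$. By (F4), its kernel in $\mathcal E$ is commensurable with the subgroup of simple equivalences.

So $\mathcal E_1$ is commensurable up to finite kernel with an arithmetic group. It contains $\mathcal E\cap\operatorname{im}\rho$ as the stabiliser of the base point of the smooth simple structure set $\mathcal S_\partial(M)$. By (F2), it remains to show that the $\mathcal E_1$-orbit of the base point is finite.

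*Normal invariants.* Let $f\in\mathcal E_1$, with normal invariant $\eta(f)\in[M/\partial M,G/O]$. Pull its underlying virtual bundle back along the collapse $DM\to M/\partial M$. Up to sign, the result is
$$\big((f\cup\mathrm{id})^{-1}\big)^*TDM-TDM,$$
whose rational Pontryagin classes vanish.

The collapse is injective on reduced cohomology, since $DM$ retracts onto its second half. The map $G/O\to BSO$ is a rational equivalence. So $\eta(f)$ lies in the finite torsion subgroup of $[M/\partial M,G/O]$. As $\eta$ is a crossed homomorphism, the subgroup $\mathcal E_2=\{f\in\mathcal E_1:\eta(f)=0\}$ has finite index in $\mathcal E_1$.

*Surgery obstructions.* Let $f\in\mathcal E_2$. Then $[f]=x\cdot[\mathrm{id}]$, where $x\in L_{d+1}^s(\mathbb Z\pi,w)$ is the obstruction of a normal bordism $W$ from $\mathrm{id}$ to $f$. We claim that a nonzero multiple of $x$ comes from $L_{d+1}(\mathbb Z)$. This is clear if $d+1$ is odd.

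Otherwise, close up $W$ by gluing on $M\times I$. Because $f\in\mathcal E$, the resulting closed manifold $\widehat W$ maps to $B\pi$, compatibly with $w$. By Novikov additivity, its multisignature is that of $x$. The multisignature of a closed manifold is a bordism invariant. Since $\pi$ is finite, $\Omega_{d+1}(B\pi,w)\otimes\mathbb Q$ is generated by manifolds mapping to a point. This proves the claim.

The elements $x$ with this property form a subgroup that contains the image of $L_{d+1}(\mathbb Z)$ with finite index. The group $L_{d+1}(\mathbb Z)$ acts on $\mathcal S_\partial(M)$ through the finite group $bP_{d+1}$. So the orbit is finite. ∎

**Proof of Theorem A.** By Proposition 7.1 and (F3), it remains to treat $\pi_k\mathrm{Diff}_\partial(M)$ for $k\ge1$.

First let $d\ge6$ be even. For closed manifolds the assertion is [BKK, Theorem A]. In general, let $N\subset M$ be the union of the handles of index $\le2$. Both $M$ and the closed double $DN$ are obtained from $N$ by attaching handles of index $\ge3$. Lemma 2.2 transfers finite generation from $DN$ to $N$, and then from $N$ to $M$.

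Now let $d\ge5$ be odd. The fibration $\mathrm{Diff}_\partial(M\times I)\to C(M)\to\mathrm{Diff}_\partial(M)$ gives exact sequences
$$\pi_kC(M)\to\pi_k\mathrm{Diff}_\partial(M)\to\pi_{k-1}\mathrm{Diff}_\partial(M\times I).$$
The left term is finitely generated by Theorem B. For $k\ge2$, the right term is finitely generated by the even-dimensional case. For $k=1$ it is abelian, by stacking in the interval direction, and it is finitely generated by Proposition 7.1. ∎

**Proof of Corollary D.** We use smoothing theory [BL; KS, Essay V]. For $d\ge5$, the groups $\pi_i(\mathrm{Top}(d)/O(d))$ are finite when $i\le d$. Morlet's equivalence
$$B\mathrm{Diff}_\partial(D^d)\simeq\Omega_0^d\big(\mathrm{Top}(d)/O(d)\big)$$
and Theorem A show that the remaining homotopy groups are finitely generated. Hence so are those of $\mathrm{Top}(d)$.

The fibre of $B\mathrm{Diff}_\partial(M)\to B\mathrm{Homeo}_\partial(M)$ is a union of components of a space of sections over $(M,\partial M)$ with fibre $\mathrm{Top}(d)/O(d)$. It is therefore small. The long exact sequence, (F2) and (F3) finish the proof. ∎
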